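\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\fb{\mathfrak{b}}
\newcommand\sK{\mathsf{K}}
\newcommand\cP{\mathcal{P}}
\newcommand\pd{\partial}
\newcommand\db{\bar\partial}
\newcommand\eps{\epsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\av}{av}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
A compact K\"ahler manifold $(X,\omega)$ of dimension $n$ is K\"ahler hyperbolic if $\omega$ has a bounded primitive $\beta$ on the universal cover. Its canonical bundle is then ample, and we find the optimal quantitative form of this fact. Writing $\fb=2\inf\|\beta\|_\infty^2$ and $\sK=2\pi c_1(K_X)$, we prove that $(n+1)[\omega]\cdot\sK^{n-1}\le\fb\,\sK^n$, that $(n+1)^n[\omega]^n\le\fb^n\sK^n$, and that $\sK-2[\omega]/\fb$ is nef.

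All three constants are best possible, and equality in either inequality characterises complex hyperbolic metrics. Nothing is assumed about the curvature of $\omega$. The volume bound extends to quasi-projective manifolds whose universal covers have bounded geometry.
\end{abstract}

\title[Sharp inequalities for K\"ahler hyperbolic manifolds]{Sharp canonical inequalities and ball rigidity for K\"ahler hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

Many of the global consequences of negative curvature in K\"ahler geometry depend only on a much softer property, isolated by Gromov in \cite{Gromov}: the K\"ahler form $\omega$ becomes the differential of a bounded $1$-form $\beta$ on the universal cover. He showed that a compact manifold $X$ with this property is of general type. Since it contains no rational curves, its canonical bundle is in fact ample (see \cite{ChenYang}). This leaves the problem of determining how positive $K_X$ must be for a given size of $\beta$, and which manifolds are extremal. We solve that problem here.

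The size of $\beta$ is measured by $\fb=2\inf\|\beta\|^2_\infty$, which equals $1$ for a ball quotient of holomorphic sectional curvature $-2$. Put $n=\dim X$ and $\sK=2\pi c_1(K_X)$. Our main results, Theorems \ref{mainthm} and \ref{rigidthm}, say that every compact K\"ahler hyperbolic manifold satisfies
\[
 [\omega]\cdot\sK^{n-1}\le\frac{\fb}{n+1}\,\sK^n
 \qquad\text{and}\qquad
 [\omega]^n\le\Bigl(\frac{\fb}{n+1}\Bigr)^n\sK^n,
\]
and that equality holds in either if and only if $\omega$ has constant holomorphic sectional curvature. Theorem \ref{nefthm} adds that $\sK-2[\omega]/\fb$ is nef, where the constant $2$ cannot be increased in any dimension.

To our knowledge, sharp inequalities of this shape were previously available in higher dimensions only under curvature hypotheses. If the holomorphic sectional curvature of $\omega$ is at most $-c<0$, then $K_X$ is ample by \cite{WuYau,TosattiYang}, and Royden's Schwarz lemma \cite{Royden} gives the inequalities with $2/c$ in place of $\fb$. Koziarz and Maubon \cite{KoziarzMaubon} proved a Milnor--Wood inequality of the first shape for representations into Hermitian Lie groups of rank at most two. When $\omega$ is K\"ahler--Einstein, the inequalities and their equality case can be deduced from Munteanu's results \cite{Munteanu1,Munteanu2} on the bottom of the spectrum, and Choi, Lee and Seo \cite{ChoiLeeSeo} characterised the ball by a K\"ahler--Einstein potential whose gradient has minimal constant length. For other inequalities on K\"ahler hyperbolic manifolds, obtained from the $L^2$ index theorem, see \cite{Eyssidieux,Li}.

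A bound on $\fb$ gives no control of curvature, so we argue differently. The constant $n+1$ arises as a sum of two contributions. The $1$ comes from an $L^2$ estimate, which shows that the canonical bundle of the universal cover is still generated by $L^2$ sections after twisting by a line bundle of curvature $-s\omega$, for any $s<1/\fb$. The $n$ comes from using the squared norms of those sections, and of their translates, as a partition of unity $(k_\nu)$. The form $\sum i\pd k_\nu\wedge\db k_\nu/k_\nu$ is then closed and represents $\sK-s[\omega]$. Averaging the translates of $\beta$ against the same partition gives a new representative of $[\omega]$, and the two forms can be compared by completing a square.

Further consequences are Corollary \ref{cherncor}, giving sharp lower bounds for the arithmetic genus in dimensions at most $3$, and Theorem \ref{logthm}, which bounds the volume of a complete K\"ahler hyperbolic metric on a quasi-projective manifold, with universal cover of bounded geometry, by the log canonical volume. We analyse equality only in the compact case.

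\smallskip

Section \ref{formsn} takes place on the universal cover, and constructs the twisted holomorphic forms. Section \ref{ineqsn} passes to the quotient. There we build the partition of unity and prove the inequalities, then treat the equality case by extracting local K\"ahler potentials with gradient of constant length, and finally turn to non-compact quotients.

\subsubsection*{Notation}

Manifolds are connected, of complex dimension $n\ge1$. For a K\"ahler form $\omega=i\sum g_{j\bar k}\,dz_j\wedge d\bar z_k$, norms are normalised so that the $dz_j$ are orthonormal wherever $g_{j\bar k}=\delta_{jk}$. This corresponds to the Riemannian metric $\omega(-,J-)$. We write $dV=\omega^n/n!$ and $\Ric(\omega)=-i\pd\db\log\det(g_{j\bar k})$. Norms and inner products without a subscript are taken with respect to $\omega$.

Given a K\"ahler form $h$ and a $2$-form $\theta$, we set $\tr_h\theta=n\,\theta\wedge h^{n-1}/h^n$. If $h$ has finite volume, we write $\av_h(f)=\int fh^n/\int h^n$. The curvature of a Hermitian holomorphic line bundle means the real form $-i\pd\db\log|e|^2$, for $e$ a local holomorphic frame. Thus the canonical bundle has curvature $-\Ric(\omega)$.

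\tableofcontents

\section{Twisted holomorphic forms}\label{formsn}

\subsection{Bounded primitives}

Every real $1$-form can be written uniquely as $\beta=\im\alpha=\frac i2(\bar\alpha-\alpha)$ with $\alpha$ of type $(1,0)$, and then $|\alpha|^2=2|\beta|^2$.

\begin{definition}
A \emph{$b$-primitive} on a K\"ahler manifold $(M,\omega)$ is a smooth $(1,0)$-form $\alpha$ with $d\im\alpha=\omega$ and $|\alpha|^2\le b$ everywhere.

For a complete K\"ahler manifold $(X,\omega)$, let $\fb=\fb(\omega)$ be the infimum of those $b$ for which the universal cover of $X$ has a $b$-primitive. We call $(X,\omega)$ \emph{K\"ahler hyperbolic} if $\fb<\infty$.
\end{definition}

Stokes' theorem on a small holomorphic disc shows that $\fb>0$. We also have $\fb(c\omega)=c\,\fb(\omega)$ for constants $c>0$, so $\omega/\fb$ is unaffected by rescaling.

For a real function $f$ and a K\"ahler form $h$, we will repeatedly use the formulae
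\begin{equation}\label{traceeq}
\begin{aligned}
 (\im\alpha\wedge df)^{1,1}&=-\tfrac i2(\alpha\wedge\db f+\pd f\wedge\bar\alpha),\\
 \tr_h(\im\alpha\wedge df)&=-\re\langle\alpha,\pd f\rangle_h.
\end{aligned}
\end{equation}

\begin{example}[Ball quotients]\label{ballex}
On the unit ball of $\mathbb C^n$, let $\varphi=-\log(1-|z|^2)$ and $\omega=i\pd\db\varphi$. This metric has holomorphic sectional curvature $-2$ and $\Ric(\omega)=-(n+1)\omega$. Since $d\im\pd\varphi=\omega$ and $|\pd\varphi|^2=|z|^2$, every compact quotient has $\fb\le1$ and $\sK=(n+1)[\omega]$.
\end{example}

\begin{example}[Products of curves]\label{prodex}
Take compact curves $(C_j,\omega_j)$ of curvature $-2$, and give $C_1\times\dots\times C_n$ the metric $\omega=\sum a_j\omega_j$. If $\alpha_j$ is a $1$-primitive for $\omega_j$, then $\sum a_j\alpha_j$ is a $(\sum a_j)$-primitive for $\omega$. Hence $\fb\le\sum a_j$, while $\sK=2\sum[\omega_j]$.
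\end{example}

\begin{remark}
On a compact manifold, replacing $\omega$ with $\omega+i\pd\db f$ changes $\fb$ only slightly if $f$ is $C^2$-small. There are therefore metrics arbitrarily close to equality in Theorem \ref{mainthm} whose curvature takes arbitrarily large values of both signs.
\end{remark}

\subsection{\texorpdfstring{$L^2$}{L2} estimates with negative curvature}

For the rest of this section, we fix a complete K\"ahler manifold $(M,\omega)$ with a $b$-primitive $\alpha$.

\begin{definition}
Following \cite{Gromov}, for $t\in\mathbb R$ let $L_t$ be the trivial Hermitian line bundle on $M$ with the unitary connection $d-it\im\alpha$. Its curvature $t\omega$ has type $(1,1)$, so $L_t$ is holomorphic, with Dolbeault operator $\db+\frac t2\bar\alpha\wedge$.
\end{definition}

\begin{lemma}\label{L2lemma}
Let $0\le s<1/b$, and let $F$ be a Hermitian holomorphic line bundle on $M$ with curvature at least $-s\omega$. For every $\db$-closed $F$-valued $(n,1)$-form $w$ in $L^2$, there is a solution of $\db v=w$ with $\|v\|\le C\|w\|$, where $C$ depends only on $s$ and $b$.
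\end{lemma}
\begin{proof}
The bundle $F\otimes L_{2/b}$ has the same underlying Hermitian bundle as $F$. Its Dolbeault operator is $\db'=\db+b^{-1}\bar\alpha\wedge$, and its curvature is at least $(2/b-s)\omega$. For a smooth compactly supported $(n,1)$-form $u$, the Bochner--Kodaira--Nakano inequality \cite[Ch.~VII]{Demailly} gives
\[
 \|\db'u\|^2+\|(\db')^*u\|^2\ge(2/b-s)\|u\|^2.
\]
Pointwise, we have $|\bar\alpha\wedge u|^2+|(\bar\alpha\wedge)^*u|^2=|\alpha|^2|u|^2\le b|u|^2$. The triangle inequality in $L^2\oplus L^2$ therefore yields
\[
 \bigl(\|\db u\|^2+\|\db^*u\|^2\bigr)^{1/2}\ge\bigl(\sqrt{2/b-s}-\sqrt{1/b}\,\bigr)\|u\|,
\]
and the coefficient is positive because $s<1/b$. As $M$ is complete, the estimate extends to all $u$ in the domains of $\db$ and $\db^*$. The standard duality argument \cite[Ch.~VIII, \S\S3--4]{Demailly} then produces $v$.
\end{proof}

\begin{remark}
When $\alpha=\pd\varphi$ for a K\"ahler potential $\varphi$, this is an estimate of Donnelly--Fefferman type \cite{DonnellyFefferman}, and the range $s<1/b$ is the one found by Berndtsson and Charpentier \cite{BerndtssonCharpentier}.
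\end{remark}

\begin{lemma}\label{interplemma}
Let $0\le s<1/b$, let $F$ be a Hermitian holomorphic line bundle with curvature $\theta$, and let $S\subset M$ be finite. Suppose that smooth functions $\psi_\delta$, for $0<\delta\le1$, are uniformly bounded above and decrease to $\psi$ as $\delta\downarrow0$. Assume that
\begin{enumerate}
 \item $\theta+i\pd\db\psi_\delta\ge-s\omega$ for all $\delta$;
 \item for each $y\in S$, the function $\psi$ is locally bounded on a punctured neighbourhood of $y$, and $e^{-\psi}$ is not integrable near $y$.
\end{enumerate}
Then the $L^2$ holomorphic sections of $K_M\otimes F$ take arbitrary values on $S$.
\end{lemma}
\begin{proof}
Choose a smooth compactly supported section $u_0$ which has the given values on $S$ and is holomorphic near $S$, such that $\psi$ is bounded on the support of $\db u_0$. Applying Lemma \ref{L2lemma} with the metric of $F$ multiplied by $e^{-\psi_\delta}$, we solve $\db v_\delta=\db u_0$ with
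\[
 \int|v_\delta|^2e^{-\psi_\delta}\,dV\le C^2\int|\db u_0|^2e^{-\psi}\,dV=:C'<\infty.
\]
The $v_\delta$ are bounded in $L^2$, so have a weak limit $v$ along some sequence $\delta\to0$. Monotonicity gives $\int|v|^2e^{-\psi_\delta}dV\le C'$ for every $\delta$, and hence $\int|v|^2e^{-\psi}dV\le C'$. Now $v$ is holomorphic near $S$, so it must vanish on $S$, and $u_0-v$ is the required section.
\end{proof}

\subsection{Generation by square-integrable sections}

\begin{definition}\label{bgdef}
We say that $M$ has \emph{bounded geometry} if there is a constant $C_0$ with $\Ric(\omega)\ge-C_0\omega$, such that every $y\in M$ is the centre of a holomorphic chart $z\colon U_y\to\{|z|<1\}$ in which
\[
 C_0^{-1}\,i\pd\db|z|^2\le\omega\le C_0\,i\pd\db|z|^2,\qquad \omega=i\pd\db\phi_y,\qquad|\phi_y|\le C_0.
\]
\end{definition}

Every covering space of a compact K\"ahler manifold has bounded geometry.

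\begin{proposition}\label{genprop}
If $M$ has bounded geometry and $0\le s<1/b$, then the $L^2$ holomorphic sections of $K_M\otimes L_{-s}$ have no common zero.
\end{proposition}
\begin{proof}
Call a finite set $S\subset M$ \emph{sparse} if the charts $U_y$ for $y\in S$ are disjoint. Fix a cut-off function $\chi$ with compact support in the unit ball, taking values in $[0,1]$ and equal to $1$ near $0$. For sparse $S$, consider the function equal to $n\chi(z)\log(|z|^2+\delta)$ on each $U_y$, $y\in S$, and to $0$ elsewhere. Its complex Hessian is at least $-C_1\omega$, for a constant $C_1>0$ independent of $S$ and $\delta$.

Put $m=C_0+C_1$, and let $H$ be the space of $L^2$ holomorphic sections of $L_m$. Lemma \ref{interplemma}, with $F=K_M^{-1}\otimes L_m$ and these weights, shows that elements of $H$ take arbitrary values on any sparse set. Moreover every $f\in H$ is bounded, by the mean value inequality for the plurisubharmonic function $|f|^2e^{m\phi_y}$ on $U_y$.

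Now fix $x\in M$. Choose $\eps>0$ with $s+\eps<1/b$, and an integer $N\ge nm/\eps$. The sections vanishing to order at least $N$ at $x$ form a subspace $H_N\subset H$ of some finite codimension $d$. Let $Z$ be its common zero set. If $S\subset Z$ is sparse, then $H/H_N$ surjects onto $\mathbb C^S$, so $|S|\le d$. The charts $U_y$ have bounded diameter, so $Z$ is bounded and hence compact. Since $\omega$ is exact, the compact analytic set $Z$ must be finite.

We can therefore find $f_1,\dots,f_r\in H_N$ having $x$ as an isolated common zero. Set
\[
 \psi_\delta=\frac\eps m\log\Bigl(\delta+\sum_j|f_j|^2\Bigr).
\]
These functions are uniformly bounded above. The functions $\log|f_j|^2$ and the constant $\log\delta$ are all $m\omega$-plurisubharmonic, so $i\pd\db\psi_\delta\ge-\eps\omega$. Near $x$, the limit $\psi$ is continuous away from $x$ and satisfies $e^{-\psi}\ge c|z|^{-2n}$ for some $c>0$. Applying Lemma \ref{interplemma} to $F=L_{-s}$ and $S=\{x\}$, with $s+\eps$ in place of $s$, gives a section which is non-zero at $x$.
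\end{proof}

\begin{remark}
Gromov obtained non-zero $L^2$ holomorphic forms from a twisted index theorem. The idea of using infinite-dimensionality on a non-compact cover to impose high-order vanishing at no cost goes back to work of Koll\'ar \cite{Kollar} and Napier--Ramachandran \cite{NapierRamachandran}.
\end{remark}

\section{Inequalities for the canonical class}\label{ineqsn}

Throughout this section, $(X,\omega)$ is a K\"ahler hyperbolic manifold whose universal cover $M$ has bounded geometry, and $\Gamma$ is the group of deck transformations. We identify $\Gamma$-invariant forms on $M$ with forms on $X$. The constructions below depend on numbers $b>\fb$ and $0<s<1/b$, and on a $b$-primitive $\alpha$ on $M$.

\subsection{Averaging the primitive}\label{avsn}

\subsubsection{A partition of unity}

By Proposition \ref{genprop}, we may choose countably many non-zero holomorphic sections $u_j$ of $K_M\otimes L_{-s}$ with no common zero, scaled so that $\sum_j\|u_j\|^2<\infty$.

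\begin{definition}\label{partitiondef}
For each index $\nu=(j,\gamma)$ with $\gamma\in\Gamma$, set $w_\nu=\gamma^*|u_j|^2$ and $\alpha_\nu=\gamma^*\alpha$. Then define
\[
 W=\sum_\nu w_\nu,\qquad k_\nu=\frac{w_\nu}{W},\qquad \xi_\nu=\pd\log k_\nu,
\]
\[
 h=-\Ric(\omega)+i\pd\db\log W,\qquad \kappa=h-s\omega.
\]
\end{definition}

Each $\alpha_\nu$ is a $b$-primitive. Pullback by $\Gamma$ permutes the pairs $(w_\nu,\alpha_\nu)$, so sums over $\nu$ descend to $X$. The $\xi_\nu$ are all defined away from a countable union of hypersurfaces, and formulae involving them are understood to hold there.

\begin{lemma}\label{fisherlemma}
The function $W$ is smooth and positive, with $\int_XW\,dV<\infty$. The series $\sum k_\nu=1$ converges absolutely in $C^1$ on compact sets, and
\begin{equation}\label{fishereq}
 \kappa=\sum_\nu k_\nu\,i\xi_\nu\wedge\bar\xi_\nu.
\end{equation}
In particular, $h$ is a complete K\"ahler form on $X$ with $h\ge s\omega$.
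\end{lemma}
\begin{proof}
We have $\int_XW\,dV=\sum_j\|u_j\|^2<\infty$. Take a small coordinate ball $U\subset M$ which injects into $X$, and write $-\Ric(\omega)-s\omega=i\pd\db\phi$ on $U$ with $\phi$ bounded. Every bundle $\gamma^*(K_M\otimes L_{-s})$ has curvature $i\pd\db\phi$ on $U$, so has a holomorphic frame of squared norm $e^{-\phi}$. Thus $w_\nu=|f_\nu|^2e^{-\phi}$ for holomorphic functions $f_\nu$ with $\sum\|f_\nu\|^2_{L^2(U)}<\infty$.

By Cauchy's estimates, the series $Q=\sum|f_\nu|^2$ converges absolutely in every $C^p$ norm on compact subsets of $U$. It is positive because the $u_j$ have no common zero. This gives the assertions about smoothness and convergence. Finally, $k_\nu=|f_\nu|^2/Q$ and $\xi_\nu=\pd f_\nu/f_\nu-\pd Q/Q$, so
\[
 \sum_\nu k_\nu\,i\xi_\nu\wedge\bar\xi_\nu
 =\frac{i\pd\db Q}{Q}-\frac{i\pd Q\wedge\db Q}{Q^2}
 =i\pd\db\log Q=\kappa.\qedhere
\]
\end{proof}

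\begin{remark}
Formula \eqref{fishereq} is the description of a Fubini--Study pullback as a Fisher information metric, familiar for the Bergman metric from \cite{Kobayashi,BurbeaRao}. The use of an equivariant family of probability measures to represent cohomology classes is in the spirit of \cite{BCG}. What we gain from holomorphicity is that the information metric is closed, and lies in a known class.
\end{remark}

\subsubsection{A new representative of the K\"ahler class}

\begin{lemma}\label{stokeslemma}
The series $\omega'=\sum_\nu\im\alpha_\nu\wedge dk_\nu$ defines a continuous $2$-form on $X$. If $X$ is compact, then $\omega'$ is a uniform limit of smooth closed forms cohomologous to $\omega$.

In general, if $h'$ is a K\"ahler form of finite volume on $X$ with $h'\ge ch$ for some constant $c>0$, then
\begin{equation}\label{stokeseq}
 \av_{h'}(\tr_{h'}\omega)=-\av_{h'}\Bigl(\sum_\nu k_\nu\re\langle\alpha_\nu,\xi_\nu\rangle_{h'}\Bigr).
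\end{equation}
\end{lemma}
\begin{proof}
Let $\eta=\sum k_\nu\im\alpha_\nu$. The $\alpha_\nu$ are uniformly bounded and
\[
 d(k_\nu\im\alpha_\nu)=k_\nu\omega-\im\alpha_\nu\wedge dk_\nu.
\]
Thus the series for $\eta$ and its termwise exterior derivative both converge locally uniformly, and $d\eta=\omega-\omega'$ as currents on $X$. When $X$ is compact, we can patch partial sums using a finite partition of unity on $X$. This gives smooth forms $\eta_l$ with $\eta_l\to\eta$ and $d\eta_l\to\omega-\omega'$ uniformly.

For the last statement, note that $h'$ is complete, and that $\eta$ and $\omega$ are bounded with respect to it. So is $\omega'$, by \eqref{fishereq} and the Cauchy--Schwarz inequality. Take compactly supported cut-off functions $0\le\chi_l\le1$ with $\chi_l\to1$ and $\sup|d\chi_l|_{h'}\to0$. Then
\[
 \int_X\chi_l(\omega-\omega')\wedge h'^{\,n-1}=-\int_Xd\chi_l\wedge\eta\wedge h'^{\,n-1}\to0.
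\]
Hence $\tr_{h'}\omega$ and $\tr_{h'}\omega'$ have the same average, and \eqref{traceeq} gives \eqref{stokeseq}.
\end{proof}

\subsubsection{Completing the square}

Let $A$ be the positive endomorphism of $(1,0)$-forms determined by $\langle a,a'\rangle_h=\langle a,Aa'\rangle$. Its eigenvalues $\lambda_j$ are those of $\omega$ with respect to $h$, so $0<\lambda_j\le1/s$. We write $|A|$ for the Hilbert--Schmidt norm.

\begin{proposition}\label{keyprop}
Assume that $h$ has finite volume, and put $\mu=\int_X\omega\wedge h^{n-1}/\int_Xh^n$. Then $s\mu<1$ and
\[
 s\,\av_h\bigl(|A-\mu\,\mathrm{id}|^2\bigr)\le b-\frac{n\mu}{1-s\mu}.
\]
In particular, $(n+sb)\mu\le b$.
\end{proposition}
\begin{proof}
At a point, choose an $\omega$-unitary frame diagonalising $h$. There $\kappa$ is diagonal with entries $\lambda_j^{-1}-s$, so \eqref{fishereq} gives
\[
 \sum_\nu k_\nu|A\xi_\nu|^2=\sum_j\lambda_j^2(\lambda_j^{-1}-s)=\tr A-s\tr A^2.
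\]
Write $\Delta=\av_h(|A-\mu\,\mathrm{id}|^2)$. Then $\av_h(\tr A)=n\mu$ and $\av_h(\tr A^2)=n\mu^2+\Delta$, while \eqref{stokeseq} for $h'=h$ reads
\[
 \av_h\Bigl(\sum_\nu k_\nu\re\langle\alpha_\nu,A\xi_\nu\rangle\Bigr)=-n\mu.
\]
For every real $c$, we thus have
\[
 0\le\av_h\Bigl(\sum_\nu k_\nu|\alpha_\nu+cA\xi_\nu|^2\Bigr)\le b-2cn\mu+c^2n\mu(1-s\mu)-c^2s\Delta.
\]
Since $\mu>0$, letting $c\to\infty$ shows that $s\mu<1$. Now take $c=(1-s\mu)^{-1}$, noting that $c\ge1$.
\end{proof}

\subsection{The inequalities on compact manifolds}

When $X$ is compact, the form $h$ represents $\sK=2\pi c_1(K_X)$. Lemma \ref{fisherlemma} therefore already recovers the ampleness of $K_X$.

\begin{theorem}\label{mainthm}
Every compact K\"ahler hyperbolic manifold $(X,\omega)$ satisfies
\begin{align}
 (n+1)\,[\omega]\cdot\sK^{n-1}&\le\fb\,\sK^n,\label{slopeeq}\\
 (n+1)^n\,[\omega]^n&\le\fb^n\,\sK^n.\label{voleq}
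\end{align}
Equality in \eqref{voleq} implies equality in \eqref{slopeeq}.
\end{theorem}
\begin{proof}
In Proposition \ref{keyprop}, the number $\mu=[\omega]\cdot\sK^{n-1}/\sK^n$ is independent of all choices. Letting $s\to1/b$ and then $b\to\fb$ gives $\mu\le\fb/(n+1)$, which is \eqref{slopeeq}. The Khovanskii--Teissier inequality for the K\"ahler classes $[\omega]$ and $\sK$ says that $([\omega]^n/\sK^n)^{1/n}\le\mu$, and the other two assertions follow.
\end{proof}

\begin{theorem}\label{nefthm}
On a compact K\"ahler hyperbolic manifold, the class $\sK-2[\omega]/\fb$ is nef. In every dimension, this statement becomes false if $2$ is replaced by a larger constant.
\end{theorem}
\begin{proof}
We have $i\alpha_\nu\wedge\bar\alpha_\nu\le b\omega$. Together with \eqref{traceeq} and \eqref{fishereq}, this gives
\[
 0\le\sum_\nu k_\nu\,i(\xi_\nu+b^{-1}\alpha_\nu)\wedge\overline{(\xi_\nu+b^{-1}\alpha_\nu)}\le\kappa-\frac2b(\omega')^{1,1}+\frac1b\omega.
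\]
By continuity, the form $\kappa-\frac2b\omega'+\frac1b\omega$ has semi-positive $(1,1)$-part everywhere. By Lemma \ref{stokeslemma}, it is a uniform limit of smooth representatives of the class $a=\sK-(s+1/b)[\omega]$. Hence $\int_Ya\wedge\theta^{p-1}\ge0$ for every irreducible analytic subset $Y$ of dimension $p\ge1$ and every K\"ahler class $\theta$. By Demailly and P\u{a}un \cite[Corollary 0.4]{DemaillyPaun}, this property characterises nef classes on a compact K\"ahler manifold. We now let $s\to1/b$ and $b\to\fb$.

In Example \ref{prodex}, if $\sK-c[\omega]/\fb$ is nef then $c\le2\fb/a_1\le2\sum_ja_j/a_1$. The last expression tends to $2$ as $a_1\to\infty$.
\end{proof}

\begin{remark}
A $b$-primitive pulls back to a $b$-primitive along any holomorphic immersion. If $N$ is any K\"ahler manifold with a $b$-primitive, and the metric on $M$ is induced by a holomorphic immersion $M\to N$, then both theorems therefore hold with $b$ in place of $\fb$. In this form, \eqref{slopeeq} is an inequality of Milnor--Wood type which requires neither symmetry nor negative curvature of the target.
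\end{remark}

\subsection{The case of equality}

\subsubsection{Potentials with gradient of constant length}

Fix a coordinate ball $U\subset M$ whose closure lies in a larger coordinate ball injecting into $X$.

\begin{definition}
Let $\cP$ be the set of smooth real functions $\varphi$ on $U$ satisfying
\[
 i\pd\db\varphi=\omega,\qquad|\pd\varphi|=1,\qquad\int_Ue^{-n\varphi}\,dV=1.
\]
For $\varphi\in\cP$, write $\Phi(\varphi)=e^{-n\varphi}\,i\pd\varphi\wedge\db\varphi$.
\end{definition}

Elements of $\cP$ are uniformly Lipschitz and uniformly bounded, and their differences are pluriharmonic. Thus $\cP$, which may be empty, is compact for the topology of smooth convergence on compact sets. By dominated convergence, $\Phi$ is continuous as a map to $L^1$ forms on $U$.

\begin{lemma}\label{compactlemma}
Let $\alpha_l$ be $b_l$-primitives on $U$ with $b_l\to1$, and let $\rho_l\ge0$ be Lipschitz functions with $\int_U\rho_l^2\,dV=1$. Suppose that
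\[
 \int_U\Bigl(|2\pd\rho_l+n\rho_l\alpha_l|^2+n^2\rho_l^2\,(b_l-|\alpha_l|^2)\Bigr)dV\to0.
\]
Then a subsequence of $\rho_l^2\,i\alpha_l\wedge\bar\alpha_l$ converges in $L^1$ to $\Phi(\varphi)$, for some $\varphi\in\cP$.
\end{lemma}
\begin{proof}
The $\rho_l$ are bounded in $W^{1,2}(U)$. After passing to a subsequence, we have $\rho_l\to\rho$ in $L^2$, and $\alpha_l\to\alpha_\infty$ in the weak-$*$ topology of $L^\infty$. Then $\|\rho\|=1$, the forms $\rho_l\alpha_l$ converge weakly in $L^2$ to $\rho\alpha_\infty$, and $2\pd\rho=-n\rho\alpha_\infty$.

The functions $\log(\rho+\eps)$ are thus Lipschitz uniformly in $\eps>0$. As $\rho\ne0$, it follows that $\rho=e^{-n\varphi/2}$ for a Lipschitz function $\varphi$ with $\pd\varphi=\alpha_\infty$. The equation $d\im\alpha_l=\omega$ passes to the limit, so $i\pd\db\varphi=\omega$ and $\varphi$ is smooth.

It remains to see that no length is lost in the weak limit. For a compactly supported real Lipschitz function $f$, Stokes' theorem and \eqref{traceeq} give $n\int f\,dV=-\int\re\langle\alpha_l,\pd f\rangle\,dV$. Taking $f=\chi\rho_l^2$ for a real test function $\chi$, we get
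\[
 n\int\chi\rho_l^2|\alpha_l|^2\,dV=n\int\chi\rho_l^2\,dV+\int\rho_l^2\re\langle\alpha_l,\pd\chi\rangle\,dV+o(1).
\]
The same identity holds for $(\rho,\alpha_\infty)$ with no error term, and the right-hand sides converge because $\rho_l^2\to\rho^2$ in $L^1$. Therefore
\[
 \int\chi\rho^2|\alpha_\infty|^2\,dV=\lim_l\int\chi\rho_l^2|\alpha_l|^2\,dV=\int\chi\rho^2\,dV,
\]
where the second equality comes from the hypothesis. So $|\alpha_\infty|=1$ and $\varphi\in\cP$. Since $\|\rho_l\alpha_l\|\to1=\|\rho\alpha_\infty\|$, the convergence $\rho_l\alpha_l\to\rho\alpha_\infty$ is strong in $L^2$, which proves the lemma.
\end{proof}

We use the convention that $R_{k\bar lj\bar m}=-\pd_k\pd_{\bar l}\,g_{j\bar m}$ at the centre of normal coordinates, and put
\[
 R^0_{k\bar lj\bar m}=R_{k\bar lj\bar m}+g_{k\bar l}\,g_{j\bar m}+g_{j\bar l}\,g_{k\bar m}.
\]
This tensor vanishes precisely when $\omega$ has constant holomorphic sectional curvature $-2$.

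\begin{lemma}\label{bochnerlemma}
For $\varphi\in\cP$, let $E=E(\varphi)$ be the symmetric tensor $E_{jk}=\nabla_k\nabla_j\varphi+\varphi_j\varphi_k$. In a unitary frame, we have
\[
 \nabla_{\bar l}E_{jk}=\sum_mR^0_{k\bar lj\bar m}\varphi_m,\qquad
 \sum_{j,k,m}R^0_{k\bar kj\bar m}\varphi_m\varphi_{\bar j}=-|E|^2.
\]
\end{lemma}
\begin{proof}
Since $\varphi_{j\bar l}=g_{j\bar l}$ is parallel, commuting derivatives gives $\nabla_{\bar l}\nabla_k\nabla_j\varphi=\sum_mR_{k\bar lj\bar m}\varphi_m$, and the first formula follows. Applying $\nabla_k$ to $\sum_j\varphi_j\varphi_{\bar j}=1$ gives $\sum_jE_{jk}\varphi_{\bar j}=0$. We apply $\nabla_{\bar k}$ to this and sum over $k$, obtaining
\[
 \sum_{j,k,m}R^0_{k\bar kj\bar m}\varphi_m\varphi_{\bar j}+\sum_{j,k}E_{jk}\,\overline{(E_{jk}-\varphi_j\varphi_k)}=0.
\]
The second sum is $|E|^2$, again because $\sum_jE_{jk}\varphi_{\bar j}=0$.
\end{proof}

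\subsubsection{Rigidity}

\begin{theorem}\label{rigidthm}
For a compact K\"ahler hyperbolic manifold $(X,\omega)$, the following are equivalent:
\begin{enumerate}
 \item[(i)] equality holds in \eqref{slopeeq};
 \item[(ii)] equality holds in \eqref{voleq};
 \item[(iii)] $\omega$ has constant negative holomorphic sectional curvature, so that $X$ is a ball quotient and $\omega$ is a multiple of its standard metric.
\end{enumerate}
\end{theorem}
\begin{proof}
In Example \ref{ballex} we have $\fb\le1$ and $\sK=(n+1)[\omega]$, so \eqref{voleq} forces $\fb=1$ and is an equality. Thus (iii) implies (ii), and we know that (ii) implies (i).

Assume (i), and rescale so that $\fb=1$ and $\mu=1/(n+1)$. For each $b>1$, carry out the construction of \S\ref{avsn} with $s=b^{-2}$. All limits below are taken as $b\downarrow1$.

\smallskip
\emph{Step 1: the form $\kappa$ converges to $n\omega$.}
Proposition \ref{keyprop} gives $\av_h(|A-\mu\,\mathrm{id}|^2)\to0$, and $A$ is uniformly bounded. The quotients $\omega^n/h^n$ and $h\wedge\omega^{n-1}/h^n$ are polynomials in the eigenvalues of $A$, so their averages tend to $\mu^n$ and $\mu^{n-1}$. These averages do not depend on $b$, and hence
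\begin{equation}\label{degreeeq}
 \sK\cdot[\omega]^{n-1}=(n+1)[\omega]^n.
\end{equation}
Since $\omega^n\le s^{-n}h^n$, the eigenvalues $\lambda_j^{-1}-s$ of $\kappa$ tend to $n$ in measure with respect to $dV$. They are non-negative, and \eqref{degreeeq} gives $\av_\omega(\tr_\omega\kappa)=n(n+1-s)\to n^2$. By Scheff\'e's lemma, $\kappa\to n\omega$ in $L^1$.

\smallskip
\emph{Step 2: the forms $\xi_\nu$ approach $-n\alpha_\nu$.}
Using \eqref{fishereq}, and \eqref{stokeseq} with $h'=\omega$, we find that
\begin{equation}\label{defecteq}
 \av_\omega\Bigl(\sum_\nu k_\nu\bigl(|\xi_\nu+n\alpha_\nu|^2+n^2(b-|\alpha_\nu|^2)\bigr)\Bigr)=n(n+1-s)-2n^2+n^2b,
\end{equation}
which tends to $0$. Put $\sigma=\sum k_\nu\,i\alpha_\nu\wedge\bar\alpha_\nu$. Then
\[
 |n^2\sigma-\kappa|\le\sum_\nu k_\nu|\xi_\nu+n\alpha_\nu|\,(|\xi_\nu|+n|\alpha_\nu|),
\]
so the Cauchy--Schwarz inequality and Step 1 show that $\sigma\to\omega/n$ in $L^1$.

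\smallskip
\emph{Step 3: the metric is an average of the forms $\Phi(\varphi)$.}
For $U$ as above, set $m_\nu=\int_Uk_\nu\,dV>0$ and $\rho_\nu=(k_\nu/m_\nu)^{1/2}$. In the notation of the proof of Lemma \ref{fisherlemma}, $\rho_\nu$ is a multiple of $|f_\nu|Q^{-1/2}$, so it is Lipschitz on $U$, with $2\pd\rho_\nu=\rho_\nu\xi_\nu$ almost everywhere. We have
\[
 \sum_\nu m_\nu=\vol(U),\qquad\sigma|_U=\sum_\nu m_\nu\,\rho_\nu^2\,i\alpha_\nu\wedge\bar\alpha_\nu.
\]
Let $\delta_\nu$ be the integral in Lemma \ref{compactlemma} for the triple $(\alpha_\nu,b,\rho_\nu)$. Then $\sum m_\nu\delta_\nu\to0$ by \eqref{defecteq}.

Given $\eps>0$, Lemma \ref{compactlemma} provides $\delta>0$ such that $\rho_\nu^2\,i\alpha_\nu\wedge\bar\alpha_\nu$ is within $\eps$ of $\Phi(\cP)$ in $L^1$ whenever $b\le1+\delta$ and $\delta_\nu\le\delta$. The indices with $\delta_\nu>\delta$ have total weight $\sum m_\nu$ tending to $0$, and the forms attached to them are bounded in $L^1$. Thus $\cP$ is non-empty, and $\omega/(n\vol(U))$ lies in the closed convex hull of $\Phi(\cP)$. Since $\cP$ is compact and $\Phi$ is continuous, there is a finite positive measure $\pi$ on $\cP$ with
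\begin{equation}\label{baryeq}
 g_{m\bar j}=\int_{\cP}e^{-n\varphi}\varphi_m\varphi_{\bar j}\,d\pi(\varphi).
\end{equation}
Both sides are continuous, so this holds at every point of $U$.

\smallskip
\emph{Step 4: the curvature.}
Integrating the second formula of Lemma \ref{bochnerlemma} against $e^{-n\varphi}d\pi$ and using \eqref{baryeq} gives
\[
 \tr_\omega\Ric(\omega)+n(n+1)=-\int_{\cP}|E(\varphi)|^2e^{-n\varphi}\,d\pi(\varphi)\le0
\]
on $U$. Such balls cover $X$, so the left-hand side is non-positive everywhere. By \eqref{degreeeq}, its integral over $X$ is zero, so it vanishes identically. Hence $E(\varphi)=0$ on $U$ for every $\varphi$ in the support of $\pi$. The first formula of Lemma \ref{bochnerlemma} now gives $\sum_mR^0_{k\bar lj\bar m}\varphi_m=0$ for these $\varphi$. Their differentials $\pd\varphi$ span every cotangent space by \eqref{baryeq}, so $R^0=0$.
\end{proof}

\begin{remark}
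Step 4 is an argument of the kind applied to Busemann functions and K\"ahler--Einstein potentials in \cite{LedrappierWang,Munteanu2,ChoiLeeSeo}. There a pointwise curvature hypothesis forces equality in the Bochner formula. Here that role is played by \eqref{degreeeq} and \eqref{baryeq}.
\end{remark}

\begin{corollary}
If $X$ is compact and $\omega$ is any K\"ahler form representing $2\pi c_1(K_X)$, then $\fb(\omega)\ge n+1$. Equality holds if and only if $X$ is a ball quotient and $\omega$ is its K\"ahler--Einstein metric.
\end{corollary}
\begin{proof}
We may assume that $\fb<\infty$, and then take $[\omega]=\sK$ in Theorems \ref{mainthm} and \ref{rigidthm}.
\end{proof}

Gromov proved that $\chi(X,K_X)$ and $(-1)^ne(X)$ are positive, where $e$ is the Euler number. In low dimensions, we obtain the optimal lower bounds.

\begin{corollary}\label{cherncor}
Let $(X,\omega)$ be compact and K\"ahler hyperbolic, and put $v=\int_X(\omega/2\pi\fb)^n$. If $n\le3$ then $\chi(X,K_X)\ge v$, and if $n\le2$ then $(-1)^ne(X)\ge(n+1)v$. In each case, equality holds exactly when $\omega$ has constant negative holomorphic sectional curvature.
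\end{corollary}
\begin{proof}
Inequality \eqref{voleq} says that $K_X^n\ge(n+1)^nv$, which settles $n=1$. As $K_X$ is ample, for $n\ge2$ Yau's inequality \cite{Yau} gives $2(n+1)c_2\cdot K_X^{n-2}\ge nK_X^n$, with equality for ball quotients. For $n=2$, we get $e(X)\ge K_X^2/3$ and $\chi(X,K_X)=(K_X^2+c_2)/12\ge K_X^2/9$. For $n=3$, we get $\chi(X,K_X)=K_X\cdot c_2/24\ge K_X^3/64$. The equality cases follow from Theorem \ref{rigidthm}.
\end{proof}

\subsection{Quasi-projective manifolds}

K\"ahler hyperbolicity was extended to non-compact quotients by McMullen \cite{McMullen}, who required finite volume. In the following statement, finiteness of the volume is part of the conclusion. Recall that the volume of a line bundle is $\vol(L)=\limsup_k n!\,h^0(L^{\otimes k})/k^n$.

\begin{theorem}\label{logthm}
Let $D$ be a simple normal crossings divisor in a projective manifold $\bar X$. Let $\omega$ be a complete K\"ahler hyperbolic metric on $X=\bar X\setminus D$, whose universal cover has bounded geometry in the sense of Definition \ref{bgdef}. Then
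\[
 \int_X\omega^n\le\Bigl(\frac{2\pi\fb}{n+1}\Bigr)^n\vol(K_{\bar X}+D).
\]
\end{theorem}
\begin{proof}
Take coordinates near a point of $D$ in which $D=\{z_1\cdots z_r=0\}$, and let $e^\phi$ be the density of $W\,dV$ with respect to Lebesgue measure. Away from $D$ we have $i\pd\db\phi=h>0$, and $e^\phi$ is integrable by Lemma \ref{fisherlemma}. The mean value inequality, on polydiscs whose first $r$ radii are $|z_j|/2$, gives $e^{\phi}\le C|z_1\cdots z_r|^{-2}$. Thus $\phi+\log|z_1\cdots z_r|^2$ extends across $D$ as a plurisubharmonic function. In other words, $h$ extends to a closed positive current in the class $2\pi c_1(K_{\bar X}+D)$.

By Boucksom's theorem \cite{Boucksom}, any closed positive current $T\in c_1(L)$ satisfies $\int T_{ac}^n\le\vol(L)$, where $T_{ac}$ is the absolutely continuous part. Hence
\[
 \int_Xh^n\le(2\pi)^n\vol(K_{\bar X}+D)<\infty,
\]
and Proposition \ref{keyprop} gives $\mu\le b/(n+sb)$.

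Since $\omega\le h/s$, the form $\omega$ has locally finite mass along $D$, so by the Skoda--El Mir theorem it also extends to a closed positive current on $\bar X$. For closed positive $(1,1)$-currents on a compact K\"ahler manifold, Darvas, Di Nezza and Lu \cite{DDL} proved that non-pluripolar products satisfy
\[
 \int\langle T_1\wedge\dots\wedge T_n\rangle\ge\prod_j\Bigl(\int\langle T_j^n\rangle\Bigr)^{1/n}.
\]
For our currents, these products put no mass on $D$ and are the usual wedge products on $X$. Therefore
\[
 \int_X\omega^n\le\mu^n\int_Xh^n\le\Bigl(\frac{2\pi b}{n+sb}\Bigr)^n\vol(K_{\bar X}+D),
\]
and we conclude by letting $s\to1/b$ and $b\to\fb$.
\end{proof}

\end{document}
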